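\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IG}{\mathbb{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cf}{C_{\mathrm{fields}}}
\newcommand{\Cl}{C_{\mathrm{lines}}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmpl}[defn]{Example}
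\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}

\begin{document}

\title{Points of Fixed Degree and Bounded Height on Flag Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the number of points of degree $e$ and bounded height on a split flag variety over $\IQ$. It holds for every parabolic subgroup, every ample class and every $e \geq 3$, and also for $e=2$ outside one borderline case. The main term comes from the individual number fields when $e$ is small and from the rational lines when $e$ is large. We determine the exact transition, at which both can contribute.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a split semisimple group over $\IQ$ and let $X = G/P$ be a flag variety. To keep the first statements short, suppose that $P$ is maximal; the body of the paper treats every $P$. Then the Picard group has an ample generator, which defines a height $H$, and the anticanonical class is $\iota$ times this generator. For a number field $K$ the height zeta function of $X(K)$ is an Eisenstein series. From this Franke, Manin and Tschinkel \cite{FMT} obtained
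$$\#\{x \in X(K) \mid H(x) \leq B\} \sim c_K B^\iota,$$
where $H$ is taken relative to $K$. We let the field vary. Denote by $N_e(B)$ the number of closed points of $X$ of degree $e$ whose height, relative to the residue field, is at most $B$.

The problem of finding the asymptotics of $N_e(B)$ has mostly been studied for $X = \IP^n$. Schmidt \cite{SchmidtQuad} solved it for $e = 2$, Gao \cite{Gao} for $n > e$, and Masser and Vaaler \cite{MV} for $n = 1$. Widmer \cite{Widmer} and Guignard \cite{Guignard} extended these results, in particular to other ground fields. Quadratic points on quadric surfaces are counted in \cite{LeRudulier} and \cite{BDLPR}. We know of no published asymptotic formula in degree $e\geq3$ for Grassmannians other than projective spaces, or for complete flag varieties of simple groups of higher rank.

There are two evident sources of points. One can sum over all fields of degree $e$, which suggests the main term $\Cf B^\iota$. On the other hand, each line $\Lambda \subseteq X$ defined over $\IQ$ carries $\sim c_\Lambda B^{e+1}$ points, which suggests $\Cl B^{e+1}$. Here
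$$\Cf = \sum_{[K:\IQ] = e} \frac{c_K}{\#\Aut(K)}, \qquad \Cl = \sum_\Lambda c_\Lambda .$$
We show that nothing else contributes.

\begin{thm}[{see Theorem \ref{thm:main}}]
Let $P$ be maximal, $e \geq 2$ and $(e,\iota) \neq (2,3)$. Then
$$N_e(B) \sim \begin{cases} \Cf B^{\iota} & \text{if } e + 1 < \iota, \\ (\Cf + \Cl) B^{\iota} & \text{if } e + 1 = \iota, \\ \Cl B^{e+1} & \text{if } e + 1 > \iota,\end{cases}$$
and the series that occur converge.
\end{thm}

The restriction cannot be dropped, because $N_2(B)$ has order $B^3 \log B$ on $\IP^2$ by \cite{SchmidtQuad}. For general $P$, let $\iota_i$ and $l_i$ be the coordinates of the anticanonical class and of the chosen ample class in the basis of fundamental weights.

\begin{thm}[{see Theorem \ref{thm:main}}]
Let $a = \max_i \iota_i/l_i$, let $b$ be the number of indices attaining this maximum, and let $a' = (e+1)/\min_i l_i$. Suppose that $e \geq 3$, or that $e=2$ and $a \neq a'$. Then $N_e(B)$ is asymptotic to an explicit positive multiple of $B^a (\log B)^{b-1}$ if $a \geq a'$, and of $B^{a'}$ if $a<a'$.
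\end{thm}

We do not treat the remaining case $e=2$, $a=a'$, nor non-split groups or other ground fields.

The proof compares $X$ with $\SL_2$, uniformly in $K$. A point of the big cell has a polar Arakelov divisor $\fa_i$ along each Schubert divisor. Write $\ell(\fa)$ for the number of sections of $\fa$. In Theorem \ref{thm:poles} we show that, in general position, at most about $\prod_i \ell(\fa_i)^{\iota_i - 1}$ points have given poles. The exponent depends on the $\iota_i$ and not on $\dim X$, which is what gives the exact transition. The moments of $\ell(\fa)$ over all fields are estimated in Theorem \ref{thm:moments}. For fields of small discriminant we need a bound with no loss in $B$, and this is Theorem \ref{thm:small}.

Several ideas come from earlier work. Organizing the count by the smallest generators of $K$ goes back to \cite{SchmidtQuad}, \cite{Gao} and \cite{Widmer}. Comparing an Eisenstein series with an integral by thickening its terms is Godement's method. We use the tail estimates of \cite{BSW} to see that a typical polynomial defines a field of nearly maximal discriminant; for a closely related result see \cite{AGL}.

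\section{Arakelov Divisors}

Implied constants may depend on $e$, on $X$ and its height, and on small parameters such as $\eps$ and $\eta$. They never depend on the number field. The letters $C$ and $\delta$ denote positive constants which may change from line to line; exponents written $C$ do not depend on $\eps$. Sums over fields run over isomorphism classes.

Let $K$ have degree $d \leq e$ and let $D_K$ be the absolute value of its discriminant. For a place $v$, let $|\cdot|_v$ extend the usual absolute value on $\IQ$ and let $d_v$ be the local degree.

\begin{defn}
A \emph{divisor} is a family $\fa = (\fa_v)$ with $\fa_v \in |K_v^\times|_v$ and $\fa_v = 1$ for almost all $v$. We put
$$\|\fa\| = \prod_v \fa_v^{d_v}, \qquad L(\fa) = \{x \in K \mid |x|_v \leq \fa_v \text{ for all } v\}, \qquad \ell(\fa) = \# L(\fa),$$
and let $\rk \fa$ be the dimension of the $\IQ$-span of $L(\fa)$. We call $\fa$ \emph{effective} if all $\fa_v \geq 1$, and \emph{generating} if in addition $\IQ(L(\fa)) = K$.
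\end{defn}

For real $t > 0$ the divisor $t\fa$ is obtained by multiplying the infinite components by $t$. We write $\lceil \fa \rceil$ for $\fa$ with its infinite components rounded up to powers of $2$. Let $\calD_K$ be the set of effective divisors with $\fa = \lceil \fa \rceil$, and let $\calG_K \subseteq \calD_K$ be the subset of generating ones. A divisor $\fb$ of a subfield is pulled back to $K$ by $\fb_v = \fb_w$ for $v \mid w$.

\begin{lem}\label{lem:div}
\begin{enumerate}[(i)]
\item If $\fc$ is effective, then $\ell(\fa\fc) \ll \|\fc\| \ell(\fa)$, and so $\ell(\fc) \ll \|\fc\|$. If $t \geq 1$ and $\rk (t\fa) \leq 2$, then $\ell(t\fa) \ll t^2 \ell(\fa)$.
\item If $\rk \fa = d$, then $\ell(\fa) \ll \|\fa\| D_K^{-1/2}$. We have $\rk\fa=d$ whenever $\|\fa\| \geq C D_K^{d/2}$.
\item If $\fa$ is generating and $\rk \fa \geq k$, then $D_K \ll \|\fa\|^{2(d-k+1)}$.
\item If $\fa$ is generating, then $\ell(\fa) \ll \|\fa\| D_K^{-\delta}$.
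\item The number of $\fa \in \calD_K$ with $\|\fa\| \leq T$ is $\ll T \min(T, D_K)^\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), split $L(\fa\fc)$ into $O(\|\fc\|)$ classes such that differences within a class lie in $L(\fa)$. The second statement is the same argument in a plane.

The finite part of $\fa$ defines a lattice in $K \otimes \IR$ and the infinite part defines a norm. The successive minima satisfy $\lambda_1 \cdots \lambda_d \asymp D_K^{1/2}/\|\fa\|$, and $\lambda_1 \geq \|\fa\|^{-1/d}$ by the product formula. Hence $\lambda_d \ll D_K^{1/2}\|\fa\|^{-1/d}$. Since $\ell(\fa) \ll \prod_j (1 + \lambda_j^{-1})$, we get (ii).

In (iii) the span $W$ of $L(\fa)$ contains $1$, so its powers increase strictly until they reach $K$. Thus $\rk \fa^{d-k+1} = d$, and (ii) applies. In (iv) we may assume $\rk \fa < d$ by (ii). Then $\ell(\fa) \ll \|\fa\|^{1-1/d}$, and we use (iii).

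The number of integral ideals of norm at most $T$ is $\ll T^{1+\eps}$ by the divisor bound and $\ll T D_K^\eps$ by the convexity bound for $\zeta_K$. Summing over the infinite components gives (v).
\end{proof}

\section{Moments over All Fields of Degree $e$}

\begin{lem}\label{lem:relative}
Let $[F:\IQ] = e/n$ and $\fb \in \calD_F$. The number of pairs $(K,\fa)$ with $[K:F] = n$, $\fa \in \calG_K$, $\fa \geq \fb$ and $\|\fa\| \leq R$ is
$$\ll R^{n+1+\eps}\|\fb\|^{-n(n+1)/2},$$
where $\|\fb\|$ is computed in $F$. There are no such pairs if $\|\fb\|^n > R$.
\end{lem}

\begin{proof}
Put $\fc = \fa/\fb$ and define $\fg \in \calD_F$ by $\fg_w = \prod_{v \mid w} \fc_v^{[K_v:F_w]}$. Then $\|\fg\| = \|\fc\| \leq R' := R\|\fb\|^{-n}$. A bounded integral combination of elements of $L(\fa)$ gives $y \in L(C\fa)$ with $K = \IQ(y)$. The $j$-th coefficient of its monic minimal polynomial over $F$ lies in $L(C\fb^j\fg)$. By Lemma \ref{lem:div} there are $\ll R'^{1+\eps}\prod_{j=1}^n (R'\|\fb\|^j)$ choices for $\fg$ and this polynomial. They determine $K$, and they determine $\fc$ up to $O(R^\eps)$ possibilities.
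\end{proof}

Call $K$ \emph{primitive} if its only subfields are $\IQ$ and $K$. For $[K:\IQ]=e$, call $\fa \in \calG_K$ \emph{typical} if $K$ is primitive and $D_K \geq \|\fa\|^{2e-3}$.

We use two known results on integral polynomials of degree $e \geq 3$ with coefficients $O(R)$. By \cite{Cohen}, only $O(R^{e+1/2+\eps})$ of them have Galois group different from $S_e$. By the tail estimates of \cite[Theorem 5]{BSW}, only $O(R^{e+1-\delta})$ of them have discriminant divisible by the square of a squarefree integer larger than $R^{1/(10e)}$.

\begin{lem}\label{lem:atypical}
Let $e \geq 3$. There are $O(R^{e+1-\delta})$ pairs $(K,\fa)$ such that $[K:\IQ]=e$, $\|\fa\| \leq R$, and $\fa \in \calG_K$ is not typical.
\end{lem}

\begin{proof}
Apply the previous proof with $F = \IQ$ and $\fb = 1$, and multiply the polynomial by the integer $\prod_p \fg_p$. We obtain an irreducible integral polynomial $f$ with coefficients $O(R)$, which determines $(K,\fa)$ up to $O(R^\eps)$ choices. We have $|\disc f| = k^2 D_K$ with an integer $k$.

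The imprimitive fields are covered by \cite{Cohen}. A volume estimate gives $O(R^{e+1-\delta})$ polynomials with $|\disc f| \leq R^{2e-5/2}$. For the remaining ones $D_K < R^{2e-3}$, so $k^2 > R^{1/2}$. By \cite{BSW} we may assume that the radical of $k$ is at most $Y = R^{1/(10e)}$.

Then $\disc f$ has a divisor $q \in (R^{1/2}/Y, R^{1/2}]$ with radical at most $Y$. There are $O(YR^\eps)$ such $q$. The discriminant is a polynomial of degree $2e-2$ and content $1$, so its zeros modulo $q$ have density $O(q^{-1/(2e-2)+\eps})$. This suffices, because $\frac{1}{10e} < (\frac12 - \frac1{10e})\frac{1}{2e-2}$.
\end{proof}

\begin{thm}\label{thm:moments}
For every $e \geq 1$ we have
\begin{equation}\label{eq:M1}
\sum_{[K:\IQ]=e}\ \sum_{\fa \in \calG_K,\ \|\fa\| \leq T} \ell(\fa)^e \ll T^{e+1+\eps}.
\end{equation}
Let $e \geq 3$ and restrict the sum to the pairs for which $K$ is imprimitive or $\rk \fa \geq 3$. Then the bound remains true with the summand $D_K^\delta\, \ell(\fa)^e$, for some $\delta=\delta(e) > 0$.
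\end{thm}

\begin{proof}
The case $e = 1$ is clear. For $e = 2$, Lemma \ref{lem:div} bounds the sum by $T^{3+\eps}\sum_{D_K \ll T^2} D_K^{-1}$. Let $e \geq 3$ and assume \eqref{eq:M1} in all smaller degrees.

\emph{Step 1.} Call $\fr \in \calG_K$ \emph{reduced} if $L(\fr/4)$ lies in a proper subfield. Given $\fa \in \calG_K$, let $t \geq 1$ be the largest power of $2$ for which the quotients of non-zero elements of $L(\fa/t)$ generate $K$. Choose a non-zero $x \in L(\fa/t)$, lying in $L(\fa/(2t))$ if possible. Let $\fr$ be the rounding of $\fa/t$ divided by the divisor $(|x|_v)_v$. Then
$$x^{-1}L(\fa/t) \subseteq L(\fr), \qquad L(\fr/4) \subseteq x^{-1}L(\fa/(2t)), \qquad x^{-1}L(\fa) \subseteq L(t\fr).$$
So $\fr$ is reduced, $\|\fr\| \ll T/t^e$ and $\ell(\fa) \leq \ell(t\fr)$. Moreover, $\fa$ is determined by $t$, $\fr$ and $x^{-1} \in L(t\fr)$. Hence the sum in \eqref{eq:M1} is at most
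\begin{equation}\label{eq:reduced}
\sum_t \sum_K \sum_{\substack{\fr \text{ reduced} \\ \|\fr\| \ll T/t^e}} \ell(t\fr)^{e+1}.
\end{equation}

\emph{Step 2.} For reduced $\fr$ with $\|\fr\| \leq R$ put $F = \IQ(L(\fr/4))$ and $n = [K:F] \geq 2$. Let $\fb \in \calD_F$ be minimal with $L(\fr/4) \subseteq L(\fb)$. Then $\fb \in \calG_F$, $\fb \leq \fr$ and $\ell(\fr) \ll \ell(\fb)\ll\|\fb\|$. By induction, the sum of $\ell(\fb)^{e+1}$ over all $(F,\fb)$ with $\|\fb\| \asymp Y$ is $\ll Y^{e+2+\eps}$. By Lemma \ref{lem:relative} these $(F,\fb)$ contribute
$$\ll R^{n+1+\eps}\, Y^{e+2-n(n+1)/2}$$
to $\sum \ell(\fr)^{e+1}$, and $Y \ll R^{1/n}$.

If $n = e$, this is $\ll R^{e+1+\eps}/Y$. If $n \leq e/2$, it is $\ll R^{e+1/2+\eps}$, because
$$\max\Big(n+1,\ \frac{e+2}{n} + \frac{n+1}{2}\Big) \leq e + \frac12 .$$
For $0 \leq \theta \leq \frac12$ we conclude that
\begin{equation}\label{eq:tail}
\sum_K \sum_{\substack{\fr \text{ reduced},\ \|\fr\| \leq R \\ \ell(\fr) \geq R^\theta}} \ell(\fr)^{e+1} \ll R^{e+1-\theta+\eps}.
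\end{equation}
Inserting $\ell(t\fr) \ll t^e\ell(\fr)$ and the case $\theta = 0$ into \eqref{eq:reduced} proves \eqref{eq:M1}.

\emph{Step 3.} For the restricted sum, fix $t$ and a dyadic range $\|\fr\| \asymp R$. Since $D_K \ll R^{2e-2}$, it is enough to bound the relevant part of \eqref{eq:reduced} by $t^{e(e+1)}R^{e+1-\delta}$. For the $\fr$ that are not typical, choose a small $\theta > 0$. Then use \eqref{eq:tail} if $\ell(\fr) \geq R^\theta$, and Lemma \ref{lem:atypical} otherwise.

If $\fr$ is typical, then $K$ is primitive, so $\rk(t\fr) \geq \rk \fa \geq 3$. By Lemma \ref{lem:div}(iii), any $s \geq 1$ with $\rk(s\fr) \geq 3$ satisfies $R^{2e-3} \ll (s^eR)^{2e-4}$. We may assume that $R$ is large. Then there is $s \asymp R^{1/(2e(e-2))}$ with $1 \leq s \leq t$ and $\rk(s\fr) \leq 2$. Lemma \ref{lem:div}(i) gives
$$\ell(t\fr) \ll (t/s)^e s^2 \ell(\fr) \leq s^{-1} t^e \ell(\fr),$$
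and \eqref{eq:tail} with $\theta = 0$ finishes the proof.
\end{proof}

\section{Flag Varieties and Heights}

We take $G$ to be a simply connected Chevalley group and $P\neq G$ a standard parabolic subgroup with Levi factor $M$. Let $\Phi_M$ be the set of positive roots of $M$ and let $\Phi_U$ be the set of the other positive roots. Let $\alpha_1, \dots, \alpha_r$ be the simple roots in $\Phi_U$, with fundamental weights $\omega_i$ and with reflections represented by $s_i \in G(\IZ)$. For a positive root $\beta$, we write $x_\beta$ for the root subgroup of $-\beta$.

The $x_\beta$ generate a group $N = U \rtimes N_M$, where the factors belong to $\Phi_U$ and $\Phi_M$. The base point $o \in X$ has stabilizer $N_M$ in $N$, and we identify $U$ with the big cell $Uo = No$. Let $y_i \colon N \to \IG_a$ be the coordinate belonging to $\alpha_i$. Its kernel $N_i$ contains $N_M$ and is normalized by the copy of $\SL_2$ attached to $\alpha_i$.

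The anticanonical class is $\sum_{\beta \in \Phi_U} \beta = \sum_i \iota_i\omega_i$. For $\mu \in \Phi_M$, the $\alpha_i$-string through $\mu$ starts at $\mu$ and has $-\langle \mu, \alpha_i^\vee\rangle$ further members. Let $\Psi_i$ be the set of all these further members, that is, of the roots $\mu + j\alpha_i$ with $\mu \in \Phi_M$ and $j \geq 1$. The sets $\Psi_i$ are disjoint. Since the sum of all positive roots pairs to $2$ with $\alpha_i^\vee$, we have
\begin{equation}\label{eq:psi}
\#\Psi_i = \iota_i - 2 .
\end{equation}

Let $V_i$ be the representation of highest weight $\omega_i$, with highest weight vector $v_i$, and let $\pi_i \colon X \to \IP(V_i)$ be the associated map. At finite places we use the norm given by the admissible lattice generated by $v_i$. At infinite places we use the Hermitian norm that is invariant under the compact form and has $\|v_i\| = 1$. For $g \in G(\IA_K)$ put
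$$H_{i,v}(g) = \|g_v v_i\|_v, \qquad H_i = \prod_v H_{i,v}^{d_v}, \qquad H = \prod_i H_i^{l_i},$$
where $l_1, \dots, l_r$ are fixed positive integers. On $G(K)$ the functions $H_i$ and $H$ descend to $X(K)$. We also put $h_v(y) = H_{i,v}(x_{\alpha_i}(y)) = \|(1,y)\|_v$ and $h = \prod_v h_v^{d_v}$. Finally, set
$$a = \max_i \frac{\iota_i}{l_i}, \quad I = \{i \mid \iota_i = a l_i\}, \quad b = \# I, \quad a' = \max_i \frac{e+1}{l_i}, \quad A = \max(a,a').$$

\begin{thm}[{\cite{FMT}, \cite{BM}, see also \cite{ST}}]\label{thm:FMT}
For every number field $K$ there is $c_K > 0$ such that
$$\#\{x \in X(K) \mid H(x) \leq B\} \sim c_K B^a(\log B)^{b-1}.$$
\end{thm}

We next move a given point away from the Bruhat cells of codimension at least two. In local inequalities, the implied constants depend only on the place of $\IQ$ below $v$ and equal $1$ for almost all of them. For a non-zero vector $f$ of polynomials, $\operatorname{Ht}(f)$ is the projective height, relative to $K$, of the vector of all coefficients.

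\begin{lem}\label{lem:specialize}
Let $f = (f_0, \dots, f_r)$ be polynomials over $K$ in $n$ variables and of degree at most $k$, with $f_0 \neq 0$. Suppose that their common zero locus in $\IG_m^n$ is empty or has codimension at least $2$. If $R$ is large in terms of $n,k,r,\eps$, then some $t \in \{1, \dots, R\}^n$ satisfies $f_0(t) \neq 0$ and $\operatorname{Ht}(f(t)) \gg_{n,k,R} \operatorname{Ht}(f)^{1-\eps}$.
\end{lem}

\begin{proof}
It suffices to specialize one variable at a time. Regard $f$ as a vector $p = (p_j)$ of polynomials in the first variable. After dividing by a power of this variable, the $p_j$ have no common root. So $\sum q_jp_j = 1$ with $\deg q_j \leq k$, and by Cramer's rule we may arrange $\prod_v (|p|_v|q|_v)^{d_v} \ll \operatorname{Ht}(f)^C$.

For $1 \leq \tau \leq R$ put $\lambda_v(\tau) = \log(|p|_v/|p(\tau)|_v)$. Then $\lambda_v(\tau) \leq \log(|p|_v|q|_v) + O_R(1)$. By Lagrange interpolation, $\lambda_v(\tau) \leq O_R(1)$ for all but at most $k$ values of $\tau$. Hence
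$$\sum_{\tau = 1}^R \log\frac{\operatorname{Ht}(p)}{\operatorname{Ht}(p(\tau))} = \sum_{\tau, v} d_v\lambda_v(\tau) \leq Ck\log \operatorname{Ht}(f) + O_R(1).$$
Each term on the left is at least $-O_R(1)$. By B\'ezout's theorem, all but $O(1)$ values of $\tau$ preserve the hypotheses on $f$. For one of these the term is $O(R^{-1}\log \operatorname{Ht}(f)) + O_R(1)$.
\end{proof}

Embed $X$ in $\IP(V)$, where $V \subseteq \bigotimes V_i$ is the irreducible representation generated by $\bigotimes v_i$. Let $\sigma_0$ be the highest weight coordinate, so that $\{\sigma_0 \neq 0\}$ is the big cell, and put $\sigma_i = \sigma_0 \circ s_i^{-1}$. The Bruhat cells of codimension one are the $Ns_io \subseteq s_iUo$. So the common zeros of $\sigma_0, \dots, \sigma_r$ on $X$ have codimension at least $2$.

For $u \in U(K)$, with $uo$ represented by $x \in V\otimes K$, define $\fg(u) \in \calD_K$ by rounding the divisor with components
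$$\|x\|_v \big/ \max_{0 \leq i \leq r} |\sigma_i(x)|_v .$$

\begin{lem}\label{lem:position}
For $\eps > 0$ there is a finite set $\Gamma \subseteq G(\IQ)$ with the following property. For every $K$ of degree $e$ and every $x \in X(K)$, some $\gamma \in \Gamma$ satisfies $\gamma x \in U(K)$ and $\|\fg(\gamma x)\| \ll \prod_i H_i(x)^\eps$.
\end{lem}

\begin{proof}
The Bruhat decomposition gives an open immersion $\varphi \colon \IG_m^n \to G$ over $\IQ$. Let $f_i(t)$ be $\sigma_i(\varphi(t)x)$, multiplied by a fixed monomial to clear denominators. The orbit map is flat, so Lemma \ref{lem:specialize} applies. Since $V$ is irreducible, the coefficients of $f$ depend linearly and injectively on $x$. Thus $\operatorname{Ht}(f) \asymp \prod_i H_i(x)$. For $t \in \{1,\dots,R\}^n$ with $f_0(t)\neq0$ we have $\|\fg(\varphi(t)x)\| \asymp_R \operatorname{Ht}(f)/\operatorname{Ht}(f(t))$. So we can take $\Gamma = \varphi(\{1, \dots, R\}^n)$.
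\end{proof}

\begin{lem}\label{lem:local}
Let $u \in U(K)$, $y_j = y_j(u)$ and $\fg = \fg(u)$. For a place $v$ choose $i$ with $|y_i|_v$ maximal. Then $uo = n\,x_{\alpha_i}(y_i)o$, where $n \in N_i(K_v)$ has coordinates $\ll \fg_v^C$. Moreover, $H_{j,v}(u) \ll \fg_v^C h_v(y_j)$ for all $j$.
\end{lem}

\begin{proof}
Call an element bounded if its coordinates are $\ll \fg_v^C$. Both claims are clear if $u$ is bounded. Choose $k$ with $|\sigma_k(uo)|_v$ maximal and put $s_0 = 1$. Then $uo = s_ku'o$ with $u' \in U(K_v)$ and $\prod_j H_{j,v}(u') \ll \fg_v$, so $u'$ is bounded. This settles the case $k=0$.

For $k \geq 1$ write $u' = n'x_{\alpha_k}(t)$ with $n' \in N_k$, and put $n = s_kn's_k^{-1} \in N_k$. The point $s_kx_{\alpha_k}(t)o = n^{-1}uo$ lies in the big cell and in the $\SL_2$-orbit of $o$. Therefore it equals $x_{\alpha_k}(y_k)o$. It follows that $H_{k,v}(u) \ll \fg_v^Ch_v(y_k)$, and that $H_{j,v}(u) \ll \fg_v^C$ for $j \neq k$. If $k = i$, we are done. Otherwise $|y_k|_v \leq |y_i|_v \ll H_{i,v}(u) \ll \fg_v^C$, so $u$ is bounded.
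\end{proof}

\section{Points with Prescribed Poles}

Fix a basis of weight vectors for the lattice in $V_i$. For $u \in U(K)$, the coordinates of $uv_i$ include $1$ and $\pm y_i(u)$. Define the \emph{polar divisor} $\fa_i(u) \in \calD_K$ by taking at each place the largest absolute value of a coordinate, and rounding. Then all coordinates lie in $L(\fa_i(u))$, and $\|\fa_i(u)\| \asymp H_i(u)$.

\begin{thm}\label{thm:poles}
Let $\fa_1, \dots, \fa_r \in \calD_K$ and $Q \geq 1$. The number of $u \in U(K)$ with $\fa_i(u) = \fa_i$ for all $i$ and $\|\fg(u)\| \leq Q$ is
$$\ll Q^C \prod_{i=1}^r \ell(\fa_i)^{\iota_i - 1}.$$
\end{thm}

\begin{proof}
There are $\ll Q^2\prod_i \ell(\fa_i)$ choices for $\fg = \fg(u)$ and the $y_i = y_i(u)$. Fix them. Let $N^{(k)} \subseteq N$ be generated by the $x_\beta$ with $\beta$ of height at least $k$. The $y_i$ determine $u$ modulo $N^{(2)}$.

Suppose that two of our points satisfy $u' = wu$ with $w \in U \cap N^{(k)}$ and $k \geq 2$. Let $w_\beta$ be the component of $\log w$ at a root $\beta\in\Phi_U$ of height $k$. We claim that for every $v$
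\begin{equation}\label{eq:claim}
|w_\beta|_v \ll \begin{cases} \fg_v^C\,\fa_{j,v} & \text{if } \beta \in \Psi_j, \\ \fg_v^C & \text{if $\beta$ lies in no } \Psi_j. \end{cases}
\end{equation}
By Lemma \ref{lem:div}(i), this leaves $\ll Q^C\ell(\fa_j)$, respectively $\ll Q^C$, choices for $w_\beta$. The theorem then follows from \eqref{eq:psi} by induction on $k$.

To prove the claim, choose $i$ with $|y_i|_v$ maximal and put $m = x_{\alpha_i}(y_i)$. Lemma \ref{lem:local} gives $uo = nmo$ and $u'o = n'mo$, where $z = n^{-1}n'$ has coordinates $\ll \fg_v^C$. From $u' = wu$ we get $z = (n^{-1}wn)(m\nu m^{-1})$ with some $\nu \in N_M(K_v)$. As $w$ is central modulo $N^{(k+1)}$, we have
$$\log z \equiv \log w + \Ad(m)\log \nu$$
modulo roots of height larger than $k$.

The vector $\Ad(m)\log\nu$ is supported on $\Phi_M \cup \Psi_i$. Its component at $\mu + j\alpha_i$ is a non-zero constant times $\nu_\mu y_i^j$, where $\nu_\mu$ is the component of $\log \nu$ at $\mu$. So $|w_\beta|_v \ll \fg_v^C$ for $\beta \notin \Psi_i$. If $\beta = \mu + j\alpha_i \in \Psi_i$, then $\log w$ has no component at $\beta - \alpha_i$. Hence $|\nu_\mu y_i^{j-1}|_v \ll \fg_v^C$, and the component at $\beta$ gives $|w_\beta|_v \ll \fg_v^C\max(1,|y_i|_v)$. This proves \eqref{eq:claim}.
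\end{proof}

Together with Lemmas \ref{lem:position} and \ref{lem:div} this yields

\begin{cor}\label{cor:uniform}
For $B_1,\dots,B_r\geq1$ and uniformly in $K$ of degree $e$, we have
$$\#\{x \in X(K) \mid H_i(x) \leq B_i \text{ for all } i\} \ll \prod_i B_i^{\iota_i + \eps}.$$
\end{cor}

\section{Unfolding Along a Line}

We now remove the factor $B^\eps$, at the price of using only one index $i$. Put $U_i = U \cap N_i$. Haar measures are products of local measures in the root coordinates, giving volume $1$ to the local integers and to the archimedean unit balls. For $y \in K$ let $\fa_y \in \calD_K$ be the rounding of $(\max(1,|y|_v))_v$, so that $\|\fa_y\| \asymp h(y)$.

\begin{lem}\label{lem:unfold}
For $y \in K$, the number of $u \in U(K)$ with $y_i(u) = y$ and $H(u) \leq B$ is
$$\ll \ell(\fa_y)^{\iota_i-2}\, \vol\{w \in U_i(\IA_K) \mid H(w)h(y)^{l_i} \leq CB\}.$$
\end{lem}

\begin{proof}
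These points are $u = mn$ with $m = x_{\alpha_i}(y)$ and $n \in U_i(K)$. Take an Iwasawa decomposition $m = \kappa p$ in $\SL_2(\IA_K)$, with $\kappa$ in the maximal compact subgroup and $p$ upper triangular. Let $n^p$ be the first component of $pnp^{-1} \in U_i(\IA_K)N_M(\IA_K)$. Then
\begin{equation}\label{eq:iwasawa}
H(mn) = H(n^p)h(y)^{l_i}.
\end{equation}
Let $\Omega \subseteq U_i(\IA_K)$ be the product of the local unit balls. Left multiplication by $\Omega^{-1}$ changes $H$ by a bounded factor. By integrating over $w$, it therefore suffices to show that each translate $\Omega w$ contains $n^p$ for $\ll \ell(\fa_y)^{\iota_i - 2}$ elements $n$.

Filter $N_i$ by the sum of the coefficients of the simple roots other than $\alpha_i$. This filtration is central and stable under $\SL_2$. Let $E$ be the $k$-th graded piece and let $E_M \subseteq E$ be the part belonging to $\Phi_M$. The subspace $E_M$ is stable under $p$.

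Suppose that $n$ and $n' = zn$ both belong to the given translate, with $z\in U_i(K)$ in the $k$-th step of the filtration, and let $\bar z$ be its class in $E(K)$. The class of $n'^p(n^p)^{-1} \in \Omega\Omega^{-1}$ in $E/E_M$ is that of $\Ad(p)\bar z$. We apply $\kappa$ and use $\Ad(\kappa)E_M = \Ad(m)E_M$. This shows that the class of $\Ad(m)\bar z$ in $E/\Ad(m)E_M$ lies in the image of an adelic box of bounded size in $E(\IA_K)$. This class is $K$-rational and determines $\bar z$.

Decompose $E$ into $\alpha_i$-strings. A string that does not meet $\Phi_M$ allows $O(1)$ possibilities. On a string $\mu, \dots, \mu + j\alpha_i$ with $\mu \in \Phi_M$, there are fixed rational coordinates $c_0, \dots, c_j$ in which $\Ad(m)E_M$ is spanned by $(1,y,\dots,y^j)$. The $j$ linear forms $c_t - yc_{t-1}$ are coordinates on the quotient. On our class they take values in $L(\fc\fa_y)$ with $\fc$ effective and $\|\fc\| \ll 1$. So this string allows $\ll \ell(\fa_y)^j$ possibilities. Multiplying over all strings and all $k$ and using \eqref{eq:psi} gives the claim.
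\end{proof}

For $\beta \in \Phi_U$ put
$$z_\beta(s) = \operatorname{ht}(\beta^\vee) + \sum_j (sl_j - \iota_j)\langle \omega_j, \beta^\vee\rangle, \qquad Z_\beta(s) = \int_{\IA_K} h(y)^{-1-z_\beta(s)}\,\mathrm{d}y,$$
where $\operatorname{ht}$ is the height of a coroot.

\begin{lem}\label{lem:GK}
For large $s$ we have $\int_{U_i(\IA_K)} H(w)^{-s}\,\mathrm{d}w = c\prod_{\beta \in\Phi_U\setminus\{\alpha_i\}} Z_\beta(s)$, where $c \asymp 1$ does not depend on $s$.
\end{lem}

\begin{proof}
The Gindikin--Karpelevich formula \cite{Langlands} states that
$$\int_{U(\IA_K)} H(u)^{-s}\,\mathrm{d}u = c\prod_{\beta \in \Phi_U} \int_{\IA_K} h(y)^{-1-\langle \lambda, \beta^\vee\rangle}\,\mathrm{d}y, \qquad \lambda = s\sum_j l_j\omega_j - \rho,$$
where $\rho$ is half the sum of the positive roots. The longest Weyl element $w_M$ of $M$ permutes $\Phi_U$, fixes the $\omega_j$, and satisfies $w_M\rho = \sum_j \iota_j\omega_j - \rho$. So the product equals $\prod_{\beta\in\Phi_U} Z_\beta(s)$.

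On the other hand, \eqref{eq:iwasawa} also holds for adelic $y$ and $n$. The roots in $\Phi_U\setminus\{\alpha_i\}$ have total pairing $\iota_i-2$ with $\alpha_i^\vee$, so $\mathrm{d}n = h(y)^{\iota_i-2}\,\mathrm{d}n^p$. Hence the integral over $U$ is $Z_{\alpha_i}(s)$ times the integral over $U_i$.
\end{proof}

\begin{thm}\label{thm:small}
Let $\vartheta = \min_{i \in I}(\iota_i - 1)/2$. There is $\eta_0 > 0$ such that, for $B \geq 2$ and all $K$ of degree $e$ with $D_K \leq B^{\eta_0}$,
$$\#\{x \in X(K) \mid H(x) \leq B\} \ll D_K^{-\vartheta+\eps}B^a(\log B)^{b-1}.$$
\end{thm}

\begin{proof}
By Lemma \ref{lem:position} it suffices to count $u \in U(K)$ with $H(u) \ll B$ and $\|\fg(u)\| \ll B^{\eta_0}$.

First suppose that $h(y_i(u)) \leq CD_K^{e/2}$ for all $i \in I$. By Lemma \ref{lem:local} we then have $H_i(u) \ll B^{C\eta_0}$ for $i \in I$. Since $\iota_j < al_j$ for $j \notin I$, Corollary \ref{cor:uniform} gives $O(B^{a-\delta+C\eta_0})$ such points, with $\delta$ and $C$ independent of $\eta_0$. This is acceptable if $\eta_0$ is small.

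Now fix $i \in I$ and count the points with $h(y_i(u)) > CD_K^{e/2}$. Let $\nu_i$ be the measure on $[1,\infty)$ which has mass $\ell(\fa_y)^{\iota_i-2}$ at $h(y)^{l_i}$ for each $y\in K$ with $h(y) > CD_K^{e/2}$. At most $\ell(\fa)$ elements $y$ have $\fa_y = \fa$. So Lemma \ref{lem:div}(ii) and (v) give
$$\nu_i([1,T]) \ll D_K^{-(\iota_i-1)/2+\eps}\,T^a .$$

Each $Z_\beta(s)$ has the form $\int t^{-s}\,\mathrm{d}\nu_\beta(t)$ for a positive measure $\nu_\beta$ on $[1,\infty)$. By Lemmas \ref{lem:unfold} and \ref{lem:GK}, our count is bounded by a constant times the mass of $[1,CB]$ under the multiplicative convolution of $\nu_i$ and the $\nu_\beta$ with $\beta \neq \alpha_i$.

Lemma \ref{lem:div}(v) gives $\vol\{y \in \IA_K \mid h(y) \leq T\} \ll T^2\min(T,D_K)^\eps$. For $\beta = \alpha_j$ with $j \in I$ this yields $\nu_\beta([1,T]) \ll D_K^\eps T^a$. For every other $\beta$ we have $z_\beta(a) > 1$, and so $\int t^{-a}\,\mathrm{d}\nu_\beta \ll 1$. Thus $b$ of the factors have growth $T^a$, and the others affect only the constant. Their convolution satisfies the stated bound.
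\end{proof}

\section{Points on Rational Lines}

\begin{defn}
A \emph{line of type $i$} is a curve $\Lambda \subseteq X$ on which $\pi_j$ is constant for $j \neq i$ and which $\pi_i$ maps isomorphically onto a line. It is \emph{critical} if it is defined over $\IQ$ and $e + 1 = Al_i$.
\end{defn}

The $\SL_2$-orbit of $o$ attached to $\alpha_i$ is a line of type $i$. So critical lines exist exactly when $a' \geq a$. A closed point of degree at least $2$ lies on at most one of them.

\begin{lem}\label{lem:lines}
Suppose that $a' > a$ and $e\geq2$, or that $a' = a$ and $e \geq 3$. A critical line $\Lambda$ contains $\sim c_\Lambda B^{a'}$ closed points of degree $e$ and height at most $B$, with $c_\Lambda > 0$. The series $\Cl = \sum_\Lambda c_\Lambda$ over the critical lines converges, and their union contains $\sim \Cl B^{a'}$ such points. Only $o(B^{a'})$ of these have a given residue field.
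\end{lem}

\begin{proof}
Let $p,q$ be a reduced basis for the lattice points of $V_i$ in the plane above $\pi_i(\Lambda)$. We also regard $p,q$ as rational points of $\Lambda$, with heights taken over $\IQ$. Closed points of degree $e$ correspond, up to sign, to primitive irreducible polynomials
$$f = f_0t^e + \dots + f_e = f_0\prod_k (t - y_k).$$
By Gauss's lemma, $H_i$ takes the value $\mathcal N(f) = |f_0|\prod_k \|p + y_kq\|$ at this point. The condition $H \leq B$ becomes $\mathcal N(f) \leq T$, where
$$T^{l_i} = B\prod_{j \neq i} H_j(p)^{-el_j}.$$
The function $\mathcal N$ extends continuously to $\IR^{e+1}$, is homogeneous of degree one and vanishes only at $0$. Counting primitive vectors and discarding the reducible ones gives the asymptotic formula, with
$$c_\Lambda = \frac{\vol\{\mathcal N \leq 1\}}{2\zeta(e+1)}\prod_{j \neq i} H_j(p)^{-el_ja'}.$$

As the basis is reduced, we have $|f_k| \ll T\|p\|^{k-e}\|q\|^{-k}$ uniformly in $\Lambda$. If there is any point, then all these bounds are $\gg 1$, because $f_0f_e \neq 0$. So the number of points is
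$$\ll T^{e+1}(\|p\|\|q\|)^{-e(e+1)/2} = B^{a'}\big(H(p)H(q)\big)^{-ea'/2}.$$
Our hypothesis gives $ea'/2 > a$, so the sum over $p,q \in X(\IQ)$ converges by Theorem \ref{thm:FMT}. The remaining claims follow by dominated convergence. For the last one we use that a fixed line has $O_{K,\Lambda}(B^{2/l_i})$ points over a fixed field $K$.
\end{proof}

\section{The Asymptotic Formula}

From now on we assume that $e \geq 3$, or that $e = 2$ and $a \neq a'$.

\begin{thm}\label{thm:large}
For every $\eta > 0$ there is $\delta > 0$ with the following property. Only $O(B^{A-\delta})$ closed points of degree $e$ and height at most $B$ lie on no critical line and have a residue field $K$ with $D_K > B^\eta$.
\end{thm}

\begin{proof}
The group $G(\IQ)$ permutes the critical lines. By Lemma \ref{lem:position} we may therefore count pairs $(K,u)$ with $u \in U(K)$ of degree $e$ and $\|\fg(u)\| \ll B^\eps$. We fix dyadic ranges $\|\fa_j(u)\| \asymp B_j$ with $\prod_j B_j^{l_j} \ll B$, and we fix the set $J$ of indices for which $\fa_j(u)$ is generating. By Theorem \ref{thm:poles} it suffices to show that
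$$S = \sum_K \sum_{\fa_1, \dots, \fa_r} \prod_j \ell(\fa_j)^{\iota_j - 1} \ll B^{A-\delta},$$
where the sum runs over the data that occur. Put $m_j = \max(\iota_j, e+1)$, so that $m_j \leq Al_j$. We have three estimates.

\begin{enumerate}[(a)]
\item Let $j \notin J$. Then $F_j = \IQ(L(\fa_j))$ is a proper subfield containing the coordinates of $uv_j$. So $\fa_j$ is pulled back from a divisor in $\calG_{F_j}$ which has the same sections and norm $\ll B_j^{1/2}$. For fixed $K$ this gives $\sum_{\fa_j} \ell(\fa_j)^{\iota_j-1} \ll B_j^{\iota_j/2+\eps}$. As $K$ varies, \eqref{eq:M1} leaves $\ll B_j^{(e+2)/4+\eps}$ possibilities for $F_j$.
\item Let $j \in J$. For fixed $K$, Lemma \ref{lem:div}(iv) gives $\sum_{\fa_j} \ell(\fa_j)^{\iota_j-1} \ll B_j^{\iota_j+\eps}D_K^{-\delta}$.
\item Let $i \in J$. By \eqref{eq:M1} we have $\sum_K\sum_{\fa_i} \ell(\fa_i)^{\iota_i-1} \ll B_i^{m_i+\eps}$. If $\iota_i > e+1$, then Lemma \ref{lem:div}(iv) and $D_K>B^\eta$ give an additional factor $B^{-\delta}$.
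\end{enumerate}

If $J$ is empty, then $K$ is a compositum of the $F_j$, and it is determined by them up to $O(1)$ choices. By (a) the exponent of $B_j$ in $S$ is at most $\frac{\iota_j}2 + \frac{e+2}4 + \eps \leq \frac{3m_j+1}4 + \eps$. This is smaller than $Al_j$ for every $j$, which suffices.

If $\#J \geq 2$, we use (c) for one index of $J$, (b) for the other indices of $J$, and (a) for the rest. The factor $D_K^{-\delta} \leq B^{-\eta\delta}$ gives the saving.

Let $J = \{i\}$. Then (a) and (c) suffice if $\iota_i > e+1$ or if $m_i < Al_i$. So we may assume $\iota_i \leq e+1 = Al_i$. We claim that $K$ is imprimitive or $\rk \fa_i \geq 3$.

Suppose not. Then $F_j = \IQ$ for $j \neq i$, so $u$ lies in a fibre $X'$ of $(\pi_j)_{j \neq i}$ which is defined over $\IQ$. The map $\pi_i$ embeds $X'$ as a highest weight orbit of a Levi subgroup. Such an orbit is an intersection of quadrics by Kostant's theorem, see \cite{Lichtenstein}. Since $\rk\fa_i \leq 2$, the $e$ distinct conjugates of $\pi_i(u)$ lie on a rational line. If $e \geq 3$, this line is contained in $\pi_i(X')$. If $e = 2$, then $a \neq a'$ forces $\iota_i = 2$. Then $\alpha_i$ is orthogonal to $\Phi_M$, and $X'$ is itself a line. In both cases $u$ lies on a critical line, which was excluded.

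For $e = 2$ the claim shows that no points remain. For $e \geq 3$ we have $\ell(\fa_i)^{\iota_i-1} \leq \ell(\fa_i)^e$, and the second part of Theorem \ref{thm:moments} improves (c) by a factor $B^{-\eta\delta}$.
\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a split flag variety over $\IQ$ and let $H = \prod_i H_i^{l_i}$. Suppose that $e \geq 3$, or that $e = 2$ and $a \neq a'$. Then
$$N_e(B) \sim \begin{cases} \Cf\, B^a(\log B)^{b-1} & \text{if } a > a', \text{ or if } a = a' \text{ and } b \geq 2, \\ (\Cf + \Cl)\, B^a & \text{if } a = a' \text{ and } b = 1, \\ \Cl\, B^{a'} & \text{if } a < a'. \end{cases}$$
The series $\Cf = \sum_{[K:\IQ]=e} c_K/\#\Aut(K)$ converges if $a \geq a'$, and the series $\Cl$ converges if $a \leq a'$.
\end{thm}

\begin{proof}
The points on critical lines are counted by Lemma \ref{lem:lines}. By Theorem \ref{thm:large} it remains to count the other points with $D_K \leq B^\eta$, where $\eta \leq \eta_0$ is small. By Schmidt \cite{SchmidtFields} there are $O(Y^{(e+2)/4})$ fields of degree $e$ with $D_K \leq Y$. If $a < a'$, Theorem \ref{thm:small} therefore bounds these points by $O(B^{a+\eta(e+2)/4+\eps}) = o(B^{a'})$.

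Let $a \geq a'$. For $i \in I$ we have $\iota_i = al_i \geq e+1$, with strict inequality if $e = 2$. Hence $\vartheta > (e+2)/4$, and $\sum_K D_K^{-\vartheta+\eps}$ converges.

Fix $K$. The points of $X(K)$ defined over proper subfields number $O_K(B^{a/2+\eps})$, and the points of degree $e$ on critical lines number $o(B^a)$. Each closed point with residue field $K$ gives $\#\Aut(K)$ elements of $X(K)$. By Theorem \ref{thm:FMT}, the field $K$ thus contributes
$$\sim \frac{c_K}{\#\Aut(K)}\,B^a(\log B)^{b-1}.$$
Theorem \ref{thm:small} allows us to sum over $K$ by dominated convergence. This shows that $\Cf$ is finite and proves the formula.
\end{proof}

\begin{exmpl}
Let $X$ be the Grassmannian of $k$-dimensional subspaces of $\IQ^n$, where $n \geq 4$ and $0<k<n$, with the Pl\"ucker height. Then $\iota = n$, and for every $e \geq 2$ we get
$$N_e(B) \sim c\,B^{\max(n,e+1)}$$
with $c>0$. For $e < n-1$, every field of degree $e$ receives a positive proportion of the subspaces, and these proportions add up to $1$. For $e > n-1$, almost all subspaces of degree $e$ lie between a rational subspace of dimension $k-1$ and one of dimension $k+1$. For $e = n-1$ both kinds have positive proportion. The first such case beyond projective space is that of cubic planes in four-space.

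For the complete flag variety with its anticanonical height we have $\iota_i = l_i = 2$. So $N_e(B) \sim \Cl B^{(e+1)/2}$ for every $e \geq 2$.
\end{exmpl}

\begin{thebibliography}{BDL+25}

\bibitem[AGL+26]{AGL} S. Arango-Pi\~neros, F. Gundlach, R. J. Lemke Oliver, K. J. McGown, W. Sawin, A. Serrano L\'opez, A. Shankar, I. Varma, \emph{Counting number fields of fixed degree by their smallest defining polynomial}, arXiv:2602.06943.

\bibitem[BDL+25]{BDLPR} F. Balestrieri, K. Destagnol, J. Lyczak, J. Park, N. Rome, \emph{Counting quadratic points on Fano varieties}, arXiv:2505.17940.

\bibitem[BM90]{BM} V. V. Batyrev, Yu. I. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990).

\bibitem[BSW25]{BSW} M. Bhargava, A. Shankar, X. Wang, \emph{Squarefree values of polynomial discriminants II}, Forum Math. Pi 13 (2025).

\bibitem[Coh81]{Cohen} S. D. Cohen, \emph{The distribution of Galois groups and Hilbert's irreducibility theorem}, Proc. London Math. Soc. 43 (1981).

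\bibitem[FMT89]{FMT} J. Franke, Yu. I. Manin, Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).

\bibitem[Gao95]{Gao} X. Gao, \emph{On Northcott's theorem}, Ph.D. thesis, University of Colorado, 1995.

\bibitem[Gui17]{Guignard} Q. Guignard, \emph{Counting algebraic points of bounded height on projective spaces}, J. Number Theory 170 (2017).

\bibitem[Lan71]{Langlands} R. P. Langlands, \emph{Euler Products}, Yale University Press, 1971.

\bibitem[LeR14]{LeRudulier} C. Le Rudulier, \emph{Points alg\'ebriques de hauteur born\'ee}, Ph.D. thesis, Universit\'e de Rennes 1, 2014.

\bibitem[Lic82]{Lichtenstein} W. Lichtenstein, \emph{A system of quadrics describing the orbit of the highest weight vector}, Proc. Amer. Math. Soc. 84 (1982).

\bibitem[MV07]{MV} D. Masser, J. D. Vaaler, \emph{Counting algebraic numbers with large height II}, Trans. Amer. Math. Soc. 359 (2007).

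\bibitem[Sch95a]{SchmidtQuad} W. M. Schmidt, \emph{Northcott's theorem on heights II. The quadratic case}, Acta Arith. 70 (1995).

\bibitem[Sch95b]{SchmidtFields} W. M. Schmidt, \emph{Number fields of given degree and bounded discriminant}, Ast\'erisque 228 (1995).

\bibitem[ST99]{ST} M. Strauch, Yu. Tschinkel, \emph{Height zeta functions of toric bundles over flag varieties}, Selecta Math. 5 (1999).

\bibitem[Wid09]{Widmer} M. Widmer, \emph{Counting points of fixed degree and bounded height}, Acta Arith. 140 (2009).

\end{thebibliography}

\end{document}
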